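\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\bk}{\mathbf k}
\newcommand{\bl}{\mathbf l}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Lattice points in almost all diagonal ellipsoids]
{Bounds on the lattice point remainder\\ for almost all diagonal ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P21, 42B25, 35P20}
\keywords{Lattice points in ellipsoids, Jarn\'ik's metric theorem, theta functions, maximal functions, Weyl's law.}

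\begin{abstract}
Jarn\'ik proved in 1928 that, for almost every positive diagonal quadratic form in $n\ge4$ variables, the lattice point remainder of the associated ellipsoid of radius $r$ is $O(r^{n/2+\eps})$. We show that $n/2$ is not the true exponent: the remainder is $O(r^{n/2-1/5+\eps})$ in every dimension. This follows from an $L^4$ bound, in the coefficients of the form, for the supremum of the remainder over all radii. As an application, the eigenvalue counting function of almost every box has an expansion with $[n/2]+1$ terms, and this number of terms is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Counting the integer points in a large ellipsoid is one of the oldest problems of analytic number theory. It is also the problem of counting the eigenvalues of a flat torus. Let $n\ge2$. For $a\in(0,\infty)^n$ put $Q_a(y)=a_1y_1^2+\dots+a_ny_n^2$, and for $x\in\RR^n$ and $r\ge0$ define the remainder
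\begin{equation}\label{defP}
P_{a,x}(r)=\#\{k\in\ZZ^n:\ Q_a(k-x)\le r^2\}-\frac{\omega_n\,r^n}{\sqrt{a_1\cdots a_n}},
\end{equation}
where $\omega_n$ is the volume of the unit ball. We write $P_a$ when $x=0$. The problem is to find the order of growth of $P_a$. We refer to \cite{IKKN} for its history.

A lower bound that goes back to Landau holds for every $a$ (see \cite{Hl} and \cite[Section 3.2]{IKKN}):
\begin{equation}\label{omega}
\limsup_{r\to\infty}\,r^{-(n-1)/2}|P_a(r)|>0 .
\end{equation}
In the other direction, the work of Bentkus and G\"otze \cite{BG} and of G\"otze \cite{Go2} gives $P_a(r)=O(r^{n-2})$ for all ellipsoids when $n\ge5$, and this is sharp for rational ones. For $n=3$ the exponent $231/158$ of Guo \cite{Gu} applies to all ellipsoids, and for $n=2$ there is Huxley's exponent $131/208$, see \cite{Hu}.

\subsubsection*{Generic ellipsoids}
The remainder of a typical ellipsoid is much smaller than that of a rational one. Jarn\'ik \cite{J1} proved that, for $n\ge4$ and almost every $a$,
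\begin{equation}\label{jarnik}
P_a(r)=O(r^{n/2+\eps}).
\end{equation}
He later showed that, on average over $r$, the remainder of almost every diagonal form has size $r^{(n-1)/2}$ up to logarithms \cite{J2}. It is therefore natural to expect \eqref{jarnik} to hold with $(n-1)/2$ in place of $n/2$. For ellipsoids that need not be diagonal, the analogue of \eqref{jarnik} is due to Schmidt \cite{Sc}, and the exponent $(n-1)/2$ was conjectured by G\"otze \cite{Go1}. Kelmer \cite{Ke} proved this in mean square over the lattice, which gives a pointwise bound along sparse sequences of radii. Mean square bounds over the lengths of the axes were studied in \cite{HIW}.

Mean square bounds do not control all radii at once, and results for almost every lattice say nothing about the diagonal forms, which are a null set. To our knowledge the exponent in \eqref{jarnik} has not been lowered in any dimension $n\ge4$. Our first result lowers it in all of them.

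\medskip
\noindent{\bf Theorem A.} {\it Let $n\ge2$ and $x\in\RR^n$. For almost every $a\in(0,\infty)^n$ and every $\eps>0$,
\[
P_{a,x}(r)=O\big(r^{\frac n2-\frac15+\eps}\big),\qquad r\to\infty .
\]}

For $n=3$ the exponent is $13/10$, and for $n=4$ it is $9/5$. For $n=2$ the theorem is weaker than the classical bounds. Theorem~A does not reach the expected exponent $(n-1)/2$, and that problem remains open.

\subsubsection*{Maximal estimates}
We deduce Theorem~A from a bound for the maximal remainder.

\medskip
\noindent{\bf Theorem B.} {\it Let $n\ge2$, let $\Omega\subset(0,\infty)^n$ be compact, and let $\eps>0$. There is a constant $C$ such that, for all $x\in\RR^n$ and $R\ge1$,
\[
\Big(\int_\Omega\ \sup_{0\le r\le R}|P_{a,x}(r)|^4\,da\Big)^{1/4}\le CR^{\frac n2-\frac15+\eps}.
\]}

\subsubsection*{Eigenvalues of boxes}
For $\ell\in(0,\infty)^n$, let $N^-_\ell(\lambda)$ and $N^+_\ell(\lambda)$ be the numbers of Dirichlet and Neumann eigenvalues of $\prod_i[0,\ell_i]$ that are at most $\lambda^2$. Set
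\[
c_j^\pm(\ell)=(\pm1)^{n-j}\,2^{-n}\pi^{-j}\omega_j\,e_j(\ell),\qquad 0\le j\le n,
\]
where $e_j$ is the $j$-th elementary symmetric polynomial and $\omega_0=1$.

\medskip
\noindent{\bf Theorem C.} {\it Let $n\ge2$. For almost every $\ell$ and every $\eps>0$,
\[
N^\pm_\ell(\lambda)=\sum_{n/2\le j\le n}c^\pm_j(\ell)\lambda^j+O\big(\lambda^{\frac n2-\frac15+\eps}\big).
\]
Moreover, $N^\pm_\ell(\lambda)-\sum_{j=0}^nc_j^\pm(\ell)\lambda^j$ is not $o(\lambda^{(n-1)/2})$.}
\medskip

Thus the terms that dominate the remainder are exactly those with $j\ge n/2$. For even $n$, the last of them is hidden by the error in \eqref{jarnik}.

Like Jarn\'ik, we write the remainder as a Fourier integral of a product of $n$ theta functions. The bound \eqref{jarnik} is what one gets by putting absolute values inside this integral, so we have to find cancellation that is uniform in the radius. We do this with a fourth moment. The average over $a$ then factors into $n$ correlations of a single theta function, and it suffices to save a power in two of them. This is in the spirit of the Hardy--Littlewood majorant principle for even exponents. At low frequencies the saving comes from Poisson summation and a count of solutions of a quaternary inequality. At high frequencies the two theta functions generate a positive measure, and positivity reduces the estimate to the low frequency one. Poisson summation and positivity have long been combined in this subject, for instance by Robert and Sargos \cite{RS}.

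\emph{Organization of the paper.} Section~2 collects mean value estimates for theta functions and some facts on semialgebraic sets. In Section~3 we derive Theorems~A and~B from two correlation estimates. The low frequency estimate is proved in Section~4 and the high frequency estimate in Section~5. Section~6 contains the applications, including Theorem~C.

\medskip
{\bf List of notation.}
\\ $\bullet$ $X\lesssim Y$ means $X\le CY$. The constants may depend on $n$ and on fixed cutoff functions, but never on the centre $x$.
\\ $\bullet$ $X\lessapprox Y$ means $X\le C_\eps R^\eps Y$ for every $\eps>0$, unless a different large parameter is specified.
\\ $\bullet$ $\widehat f(v)=\int f(\tau)e^{-\pi i\tau v}\,d\tau$, so that $\|\widehat f\|_2^2=2\|f\|_2^2$.
\\ $\bullet$ $|E|$ is the Lebesgue measure of a set $E$, and $[y]$ is the integer part of a number $y$.
\\ $\bullet$ $\Sigma=\{\bs\in[1,2]^4:\ s_1+s_4=s_2+s_3\}$, with the measure $d\bs=ds_2\,ds_3\,ds_4$.
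\\ $\bullet$ For a function $f$ on $\RR$ and $\bt\in\RR^4$, $\langle f\rangle(\bt)=f(t_1)\overline{f(t_2)}\,\overline{f(t_3)}f(t_4)$.

\section{Preliminaries}

\noindent{\bf 2.1. Theta functions.}
Let $R\ge1$ and $z=z(t)=R^{-2}-it$. For $a>0$ and $x\in\RR$ set
\[
\theta_a(t)=\sum_{k\in\ZZ}e^{-\pi az(k-x)^2}.
\]
We omit $R$ and $x$ from the notation. By Poisson summation,
\begin{equation}\label{poisson}
\theta_a(t)=(az)^{-1/2}\sum_{k\in\ZZ}e^{2\pi ikx}e^{-\pi k^2/(az)},
\qquad \frac1z=\frac{R^{-2}+it}{|z|^2}.
\end{equation}
Let $\chi\in C_c^\infty(0,\infty)$ be non-negative, and let $a_0$ be the minimum of its support. Integration by parts gives, for $\Re\zeta\ge0$ and any $A$,
\begin{equation}\label{ibp}
\Big|\int\chi(a)e^{-\pi a\zeta}\,da\Big|\le C_A\,e^{-\pi a_0\Re\zeta}(1+|\zeta|)^{-A}.
\end{equation}
The substitution $a\mapsto1/a$ gives a bound of the same form for $\int\chi(a)a^{-2}e^{-\pi\zeta/a}da$.

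We also fix $\phi(\tau)=e^{-|\tau|}\max(1-|\tau|,0)$. Its Fourier transform is even, and is a positive multiple of the convolution of a Poisson kernel with a Fej\'er kernel. Hence
\begin{equation}\label{phi}
\widehat\phi(v)\gtrsim(1+v^2)^{-1}.
\end{equation}

\begin{lemma}\label{L4}
For all $t\in\RR$ we have $\int\chi(a)|\theta_a(t)|^4\,da\lessapprox R^2+|z|^{-2}$.
\end{lemma}

\begin{proof}
Suppose first that $|t|\le1$. Expand $|\theta_a|^4$ by \eqref{poisson}. The exponentials that occur are $e^{-\pi\zeta/a}$ with $\zeta=j/z+j'/\bar z$, where $j=k_1^2+k_4^2$ and $j'=k_2^2+k_3^2$. We have $\Re\zeta=(j+j')(R|z|)^{-2}$ and $|\zeta|\ge|j-j'|/2$. Let $r_2(j)\lesssim_\eps(1+j)^\eps$ be the number of representations of $j$ as a sum of two squares. By \eqref{ibp}, the integral is at most a constant times
\[
|z|^{-2}\sum_{j,j'\ge0}\frac{r_2(j)r_2(j')\,e^{-c(j+j')/(R|z|)^2}}{(1+|j-j'|)^2}
\lessapprox|z|^{-2}(1+R^2|z|^2).
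\]

Now let $|t|>1$. For $\bk\in\ZZ^4$ put $y_j=k_j-x$, $p=\sum y_j^2$ and $q=y_1^2-y_2^2-y_3^2+y_4^2$. By \eqref{ibp} and \eqref{phi}, for every $b\in[a_0/2,a_0]$,
\[
\int\chi(a)|\theta_a(t)|^4da\lesssim\sum_\bk\frac{e^{-\pi a_0p/R^2}}{1+q^2}
\lesssim\sum_\bk e^{-\pi bp/R^2}\,\widehat\phi(bq)=\int\phi(\tau)|\theta_b(\tau)|^4d\tau .
\]
Average over $b$ and apply the first case. Since $\int|z(\tau)|^{-2}d\tau=\pi R^2$, the result follows.
\end{proof}

\begin{lemma}\label{count}
Let $K\ge1$, and let $l_1,l_2,\dots$ range over the integers in $[K,2K)$. In the following estimates $\lessapprox$ allows a factor $K^\eps$.

{\rm(i)} If $1/8\le|c_j|\le1$ for $1\le j\le4$, then $|\sum_{j\le4}c_jl_j^2|\le1$ has $\lessapprox K^2$ solutions.

{\rm(ii)} If $1/8\le|c_1|,|c_2|\le1$, $0<\delta/4\le|c_3|\le1$ and $w\ge1/4$, then the number of solutions of $|\sum_{j\le3}c_jl_j^2|\le w$ is
\[
\lessapprox wK+K^{3/2}+K(w/\delta)^{1/2}.
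\]
\end{lemma}

\begin{proof}
Take $R=K$ and $x=0$, and put $w=1$ in case (i). Let $q=\sum c_jl_j^2$. By \eqref{phi}, for each $a\in[1,2]$ the number of solutions is
\[
\lesssim\sum_{\bl}e^{-\pi a|\bl|^2/K^2}\,\widehat\phi(aq/w)=w\int\phi(w\tau)\prod_j\theta_a(c_j\tau)\,d\tau,
\]
where $\bl$ runs over all integer vectors. Averaging over $a$, and using H\"older's inequality and Lemma~\ref{L4}, we bound this by
\[
\lessapprox w\int_{|\tau|\le1/w}\prod_j\Big(K^{1/2}+\min\big(K,|c_j\tau|^{-1/2}\big)\Big)\,d\tau .
\]
This gives (i). In case (ii) the integrand is
\[
\lesssim K\big(K^{1/2}+|\delta\tau|^{-1/2}\big)+K\min(K^2,|\tau|^{-1}),
\]
and integration gives the stated bound.
\end{proof}

\noindent{\bf 2.2. Semialgebraic sets.}
Call $E\subset\RR^2$ \emph{tame} if it is a Boolean combination of $O(1)$ polynomial inequalities of degree $O(1)$, with arbitrary real coefficients. We use the following standard facts, see \cite{BCR}.

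(a) Images and preimages of tame sets under rational maps of degree $O(1)$ are tame. A tame set meets each line in $O(1)$ intervals or points.

(b) Under a rational map $\RR^2\to\RR^2$ of degree $O(1)$, each point has $O(1)$ preimages at which the Jacobian is non-zero. This is B\'ezout's theorem.

(c) If a tame set $E$ lies in a square of side $O(K)$ with $K\ge1$, then $O(|E|+K)$ integer points lie within distance $O(1)$ of $E$.

Fact (c) is a form of Davenport's lemma \cite{Da}. Indeed, a unit grid square that meets $E$ either lies in $E$ or meets $\partial E$. The set $\partial E$ lies on an algebraic curve of degree $O(1)$, which meets $O(K)$ of the squares in question.

\section{Correlation estimates and the maximal bound}

Fix $\chi$ as in Section~2 with $\prod_i\chi(a_i)\ge1$ on $\Omega$. We write $\EE$ for integration of each coefficient $a_i$ against $\chi(a_i)\,da_i$. For a family of functions $f=(f_a)_{a>0}$ define its \emph{correlation}
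\[
\rho_f(\bt)=\int\chi(a)\langle f_a\rangle(\bt)\,da .
\]

\begin{lemma}\label{fourth}
Let $f^1,\dots,f^m$ be families of continuous functions, jointly continuous in $(a,t)$. Let $T>0$, let $|g|\lesssim1$, and put
\[
I(\lambda)=\frac1T\int_T^{2T}g(t)\prod_{i=1}^mf^i_{a_i}(t)\,e^{-\pi it\lambda}\,dt .
\]
Then
\[
\EE\sup_\lambda|I(\lambda)|^4\lesssim\EE\,T\int|I(\lambda)|^4d\lambda
\lesssim\int_\Sigma\prod_{i=1}^m|\rho_{f^i}(T\bs)|\,d\bs .
\]
\end{lemma}

\begin{proof}
The first inequality is Bernstein's inequality, since $I$ has its spectrum in an interval of length $O(T)$. By Plancherel's theorem applied to $I^2$,
\begin{equation}\label{planch}
T\int|I(\lambda)|^4d\lambda=2\int_\Sigma\langle g\rangle(T\bs)\prod_i\langle f^i_{a_i}\rangle(T\bs)\,d\bs .
\end{equation}
Integrate in $a_1,\dots,a_m$, and only then take absolute values.
\end{proof}

From now on $R$ is large. Let $T_0$ and $T_1$ be the powers of $2$ with
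\[
T_0\le(R\log R)^{-1}<2T_0,\qquad T_1\le R^{-3/5}<2T_1 .
\]
We split the sum in \eqref{poisson} by setting $\theta_a^0=(az)^{-1/2}$ and
\[
\theta_a^K(t)=(az)^{-1/2}\sum_{K\le|k|<2K}e^{2\pi ikx}e^{-\pi k^2/(az)},\qquad K=1,2,4,\dots
\]
Let $\cD_T$ consist of $0$ and the powers of $2$ in $[1,4RT\log R]$. Since $\Re(1/z)=(R|z|)^{-2}$, we have, for every $A$ and all $a$ in the support of $\chi$,
\begin{align}
\theta_a(t)&=\theta^0_a(t)+O(R^{-A}),&&|t|\le T_0,\label{verylow}\\
\theta_a(t)&=\sum_{K\in\cD_T}\theta_a^K(t)+O(R^{-A}),&&T\le t\le2T,\quad T_0\le T<T_1.\label{low}
\end{align}
Let $\rho$ and $\rho^K$ be the correlations of the families $\theta$ and $\theta^K$. The following two estimates are the core of the paper.

\begin{prop}\label{Plow}
Let $T_0\le T<T_1$ and $K,K'\in\cD_T$. Then $|\rho^K(T\bs)|\lessapprox R^2$ on $\Sigma$. If $(K,K')\ne(0,0)$, then
\[
\int_\Sigma|\rho^K(T\bs)\rho^{K'}(T\bs)|\,d\bs\lessapprox R^{16/5}.
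\]
The two correlations may be formed with different centres.
\end{prop}

\begin{prop}\label{Phigh}
Let $T\ge T_1$. Then $|\rho(T\bs)|\lessapprox R^2$ on $\Sigma$, and
\[
\int_\Sigma|\rho(T\bs)|^2\,d\bs\lessapprox R^{16/5}.
\]
\end{prop}

The pointwise bounds alone would give the exponent $n/2$. The gain comes from replacing $R^4$ by $R^{16/5}$. We first show how the two propositions imply the main results.

\begin{proof}[Proof of Theorem B]
By summing over dyadic ranges of $r$, it suffices to estimate the supremum of $p(\lambda)=P_{a,x}(\sqrt\lambda)$ over $R^2/4\le\lambda\le R^2$. Put
\[
\Delta(t)=\prod_{i=1}^n\theta_{a_i}(t)-\prod_{i=1}^n\theta^0_{a_i}(t),
\]
where the $i$-th theta function has centre $x_i$. Then $|\Delta|\lesssim R^n$ and $\Delta(-t)=\overline{\Delta(t)}$. The function $p_1(\lambda)=\int_0^\lambda p$ satisfies
\[
\int_0^\infty p_1(\lambda)e^{-\pi z\lambda}d\lambda=\frac{\Delta(t)}{(\pi z)^2}.
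\]
For $h=\pm R^{-n}$, Fourier inversion therefore gives
\begin{equation}\label{perron}
\frac{p_1(\lambda+h)-p_1(\lambda)}h=e^{\pi\lambda/R^2}\int_\RR m_h(t)\Delta(t)e^{-\pi it\lambda}dt,
\qquad m_h=\frac{e^{\pi zh}-1}{2h(\pi z)^2}.
\end{equation}
Here $|m_h|\lesssim\min(|z|^{-1},R^n|z|^{-2})$. The counting function in \eqref{defP} is non-decreasing, and the volume term changes by $O(1)$ when $\lambda$ changes by $R^{-n}$. Hence, up to $O(1)$, the value $p(\lambda)$ lies between the two difference quotients in \eqref{perron}.

The range $|t|\ge R^{2n}$ contributes $O(1)$ to \eqref{perron}. So does the range $|t|\le T_0$, by \eqref{verylow}. Using conjugation for negative $t$, we are left with $O(\log R)$ integrals
\[
I_T(\lambda)=\frac1T\int_T^{2T}Tm_h(t)\Delta(t)e^{-\pi it\lambda}dt,\qquad T_0\le T\le R^{2n},
\]
with $T$ dyadic and $|Tm_h|\lesssim1$. It remains to prove that
\begin{equation}\label{goal}
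\EE\sup_\lambda|I_T(\lambda)|^4\lessapprox R^{2n-4/5}.
\end{equation}

Suppose that $T<T_1$. By \eqref{low}, $\Delta$ is, up to $O(1)$, a sum of $O(\log^nR)$ products $\prod_i\theta^{K_i}_{a_i}$ in which some $K_i$ is non-zero. Apply Lemma~\ref{fourth} to each product. Use the integral bound of Proposition~\ref{Plow} for that factor and one other, and the pointwise bound for the remaining $n-2$ factors. The result is $R^{16/5}R^{2(n-2)}=R^{2n-4/5}$.

Suppose that $T\ge T_1$. The term $\prod\theta^0_{a_i}$ contributes $O(T^{-n/2})=O(R^{3n/10})$ to $I_T$, which is acceptable. For $\prod\theta_{a_i}$ we use Lemma~\ref{fourth}, the Cauchy--Schwarz inequality for two of the factors, and Proposition~\ref{Phigh}. This gives the same bound, and proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Theorem~B, for each compact $\Omega$ and each $\eps>0$,
\[
\int_\Omega\ \sum_{j\ge0}2^{-4j(n/2-1/5+\eps)}\sup_{r\le2^j}|P_{a,x}(r)|^4\,da<\infty .
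\]
So the sum is finite for almost every $a\in\Omega$. Now take countably many $\Omega$ and $\eps$.
\end{proof}

\section{Low frequencies and a counting estimate}

Let $K\ge1$ and $0<\eta\le(10K)^{-1}$. For $\bs\in\Sigma$, let $\cS(\bs)$ be the set of integer vectors $\bk\in[K,2K)^4$ such that
\begin{equation}\label{ineq}
|\Phi_\bk(\bs)|\le\eta,\qquad
\Phi_\bk(\bs)=\frac{k_1^2}{s_1}-\frac{k_2^2}{s_2}-\frac{k_3^2}{s_3}+\frac{k_4^2}{s_4}.
\end{equation}
Put $\cN(\bs)=\#\cS(\bs)$. Since $\eta\le1/10$, an element of $\cS(\bs)$ is determined by $k_1,k_2,k_3$.

\begin{prop}\label{Pcount}
With $\lessapprox$ allowing a factor $\eta^{-\eps}$, we have
\[
\cN(\bs)\lessapprox K^2,\qquad\int_\Sigma\cN\,d\bs\lessapprox\eta K^2,\qquad
\int_\Sigma\cN^2\,d\bs\lessapprox\eta K^{7/2}.
\]
\end{prop}

\noindent{\bf 4.1. Proof of Proposition \ref{Plow}.}
Let $K\in\cD_T$ be non-zero, let $\bt=T\bs$, and write $z_j=z(t_j)$. When we expand $\langle\theta_a^K\rangle(\bt)$, the exponentials that occur are $e^{-\pi\zeta/a}$ with
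\[
\zeta=\frac{k_1^2}{z_1}+\frac{k_2^2}{\bar z_2}+\frac{k_3^2}{\bar z_3}+\frac{k_4^2}{z_4},\qquad\Re\zeta\ge0 .
\]
We have $\Im(1/z_j)=1/t_j+O(R^{-4}T^{-3})$, and $K^2R^{-4}T^{-3}\lesssim(\log R)^2/(R^2T)\lesssim1$. Hence $\Im\zeta=T^{-1}\Phi_\bk(\bs)+O(1)$.

Fix $0<\eps<1/10$ and put $\eta=R^\eps T$. Then $\eta K\lesssim R^{\eps-1/5}\log R$, so Proposition~\ref{Pcount} applies for large $R$. By \eqref{ibp},
\[
|\rho^K(T\bs)|\lesssim T^{-2}\cN(\bs)+R^{-10}.
\]
Since $K\lessapprox RT$ and $\eps$ is arbitrary, we obtain
\[
|\rho^K|\lessapprox R^2,\qquad\int_\Sigma|\rho^K|\lessapprox R^2T,\qquad
\int_\Sigma|\rho^K|^2\lessapprox R^{7/2}T^{1/2}\le R^{16/5}.
\]
If $K$ and $K'$ are both non-zero, the required bound follows from the Cauchy--Schwarz inequality. Finally $|\rho^0|\lesssim T^{-2}\lessapprox R^2$, and so $\int_\Sigma|\rho^0\rho^K|\lessapprox R^2/T\lessapprox R^3$. All these bounds are independent of the centres. \hfill$\Box$

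\medskip
\noindent{\bf 4.2. Proof of Proposition \ref{Pcount}.}
In this subsection $\lessapprox$ allows a factor $\eta^{-\eps}$. The first bound is Lemma~\ref{count}(i). For the other two we fix $s_4$ and use $(s_2,s_3)$ as coordinates, so that $s_1=s_2+s_3-s_4$. Put
\[
\Psi_\bk=s_4\Big(\frac{k_2^2}{s_2}+\frac{k_3^2}{s_3}-\frac{k_1^2}{s_1}\Big),\qquad
u_j=\frac{k_j^2}{s_j^2}\in\Big[\frac{K^2}4,4K^2\Big].
\]
The function $\Psi_\bk$ does not depend on $k_4$. Condition \eqref{ineq} implies $|\Psi_\bk-k_4^2|\le2\eta$, and
\begin{equation}\label{grad}
\nabla\Psi_\bk=s_4\,(u_1-u_2,\ u_1-u_3).
\end{equation}
Let $\gamma(\bk,\bs)$ be the least of the three distances between $u_1,u_2,u_3$.

\begin{lemma}\label{first}
For $G\ge K$ we have
\[
\int_\Sigma\#\{\bk\in\cS(\bs):\ \gamma(\bk,\bs)\le G\}\,d\bs\lessapprox\eta G .
\]
\end{lemma}

Taking $G=4K^2$ gives the second bound of Proposition~\ref{Pcount}.

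\begin{proof}
Fix $s_4,k_1,k_2,k_3$. It suffices to show that the set of $(s_2,s_3)$ at which $\gamma\le G$ and \eqref{ineq} holds for some $k_4$ has area $\lessapprox\eta G/K^3$.

An inequality $|u_i-u_j|\le\Lambda$ confines $s_i/s_j$ to an interval of length $O(\Lambda/K^2)$. This has two consequences. First, any two of $s_1,s_2,s_3$ are area preserving coordinates, so the set $E=\{\gamma\le G\}$ has area $O(G/K^2)$. Secondly, let $\sigma=\max(|u_1-u_2|,|u_1-u_3|)$. Then
\begin{equation}\label{diam}
\operatorname{diam}\{\sigma\le\Lambda\}\lesssim\Lambda/K^2 .
\end{equation}
Indeed, on this set $s_2/s_1$ and $s_3/s_1$ are determined up to $O(\Lambda/K^2)$. So is $s_4/s_1=s_2/s_1+s_3/s_1-1\in[1/2,2]$, and therefore so is $s_1$.

By \eqref{diam}, the set $\{\sigma\le\eta K\}$ has area $O(\eta^2/K^2)$, which is acceptable. The rest of $E$ is covered by $O(\log(1/\eta))$ sets of the form
\[
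E_\Lambda=\{(s_2,s_3)\in E:\ \Lambda<\sigma=|u_1-u_2|\le2\Lambda\}
\]
and the analogous sets with the indices $2$ and $3$ interchanged. The set $E_\Lambda$ is tame, so its section at a fixed $s_3$ consists of $O(1)$ intervals $J$. On each of them $\Psi_\bk$ is monotone in $s_2$, with derivative comparable to $\Lambda$ by \eqref{grad}. The squares $k_4^2$ are $K$-separated. Hence the part of $J$ on which $\Psi_\bk$ is within $2\eta$ of one of them has length
\[
\lesssim\frac\eta\Lambda\Big(1+\frac{\Lambda|J|}K\Big).
\]
By \eqref{diam}, $s_3$ ranges over an interval of length $O(\Lambda/K^2)$. Integrating in $s_3$, we find that $E_\Lambda$ contributes
\[
\lesssim\frac\eta{K^2}+\frac\eta K|E|\lesssim\frac{\eta G}{K^3}. \qedhere
\]
\end{proof}

We turn to the second moment, which counts pairs $\bk,\bl\in\cS(\bs)$. Put $v_j=l_j^2/s_j^2$ and
\[
D=D(\bk,\bl,\bs)=\det\begin{pmatrix}1&1&1\\u_1&u_2&u_3\\v_1&v_2&v_3\end{pmatrix}.
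\]
By \eqref{grad}, the map $(\Psi_\bk,\Psi_\bl)$ has Jacobian $s_4^2D$. We call the pair \emph{transversal} at $\bs$ if $|D|>K^{5/2}$, and \emph{tangential} otherwise.

\medskip
\noindent{\bf Estimate for transversal pairs.}
Fix $s_4$ and the six integers $k_j,l_j$ with $j\le3$. For $D_1\ge K^{5/2}$, let $U$ be the tame set of $(s_2,s_3)$ on which $D_1<|D|\le2D_1$. Its image $V$ under $(\Psi_\bk,\Psi_\bl)$ has area $O(D_1)$. Hence the tame set
\[
V'=\{(y,y')\in[K/2,3K]^2:\ (y^2,y'^2)\in V\}
\]
has area $O(D_1/K^2)$.

If $\bk,\bl\in\cS(\bs)$ at some point of $U$, then $(k_4,l_4)$ lies within distance $O(1)$ of $V'$. By fact (c) of Section~2.2, there are $O(D_1/K^2+K)$ such pairs $(k_4,l_4)$. For each of them, the points of $U$ at which both inequalities hold are mapped into a square of side $4\eta$. By fact (b) and the area formula, they form a set of area $O(\eta^2/D_1)$.

Sum over the $O(K^6)$ choices of the six integers and over dyadic $D_1\lesssim K^4$, and integrate in $s_4$. The transversal pairs contribute
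\[
\lessapprox K^6\eta^2\big(K^{-2}+K^{-3/2}\big)\lesssim\eta^2K^{9/2}\lesssim\eta K^{7/2}.
\]

\medskip
\noindent{\bf Estimate for tangential pairs.}
By Lemma~\ref{first} and the bound $\cN\lessapprox K^2$, the pairs with $\gamma(\bk,\bs)\le K^{3/2}$ contribute $\lessapprox\eta K^{3/2}K^2$.

Now fix $\bs$ and $\bk$ with $\gamma=\gamma(\bk,\bs)>K^{3/2}$. We claim that
\begin{equation}\label{tang}
\#\{\bl\in\cS(\bs):\ |D|\le K^{5/2}\}\lessapprox K^{7/2}/\gamma .
\end{equation}
It suffices to count the triples $(l_1,l_2,l_3)$ with $|D|\le K^{5/2}$. This condition is symmetric in the indices $1,2,3$. We may therefore assume that $u_2$ lies between $u_1$ and $u_3$, and that $|u_1-u_2|=\gamma$. Put $L=|u_1-u_3|\le4K^2$ and $\delta=\gamma/L\le1/2$. Then
\[
|D|=L\,\big|(1-\delta)v_1-v_2+\delta v_3\big| .
\]
Apply Lemma~\ref{count}(ii) with $w=K^{5/2}/L\ge1/4$. The number of triples is
\[
\lessapprox\frac{K^{7/2}}L+K^{3/2}+\frac{K^{9/4}}{\gamma^{1/2}}\lesssim\frac{K^{7/2}}\gamma,
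\]
because $\gamma\le L\le4K^2$. This proves \eqref{tang}.

By \eqref{tang} and Lemma~\ref{first}, the tangential pairs with $G/2<\gamma\le G$ contribute $\lessapprox\eta G\cdot K^{7/2}/G$. Summing over dyadic $G$ with $K^{3/2}\le G\lesssim K^2$ completes the proof of Proposition~\ref{Pcount}. \hfill$\Box$

\section{High frequencies and positivity}

We now prove Proposition~\ref{Phigh}. The pointwise bound follows from H\"older's inequality and Lemma~\ref{L4}, since $|z|^{-2}\lesssim R^{6/5}$ for $t\ge T_1/2$.

For the integral bound, let $a$ and $b$ be two coefficients, use the same centre $x$ for both, and put $F=\theta_a\overline{\theta_b}$. Then
\[
|\rho(\bt)|^2=\EE\,\langle F\rangle(\bt),\qquad F(t)=\int e^{\pi itu}\,d\mu(u),
\]
where $\mu=\mu_{a,b}$ is the finite \emph{positive} measure
\[
\mu=\sum_{k,l\in\ZZ}e^{-\pi R^{-2}(a(k-x)^2+b(l-x)^2)}\ \delta_{a(k-x)^2-b(l-x)^2}.
\]
Choose a non-negative $\psi\in C_c^\infty(1/2,4)$ that equals $1$ on $[1,2]$, and define
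\begin{align*}
H(\lambda)&=\frac1T\int\psi(t/T)F(t)e^{-\pi it\lambda}dt=\int\widehat\psi\big(T(\lambda-u)\big)\,d\mu(u),\\
M(\lambda)&=\frac1{T_1}\int\phi(t/T_1)F(t)e^{-\pi it\lambda}dt=\int\widehat\phi\big(T_1(\lambda-u)\big)\,d\mu(u).
\end{align*}
The identity \eqref{planch} holds for $H$ with $\Sigma$ replaced by the whole hyperplane $s_1+s_4=s_2+s_3$. After we apply $\EE$, its integrand is $\langle\psi\rangle(\bs)|\rho(T\bs)|^2\ge0$. Hence
\begin{equation}\label{toH}
\int_\Sigma|\rho(T\bs)|^2d\bs\lesssim\EE\,T\int|H|^4d\lambda .
\end{equation}
By Plancherel's theorem and Lemma~\ref{L4} we also have
\begin{equation}\label{H2}
\EE\,T\int|H|^2d\lambda\lesssim\frac1T\int_{T/2}^{4T}\EE|F(t)|^2dt\lessapprox R^2 .
\end{equation}

The function $M$ involves only the frequencies treated in Section~4. This gives the following decomposition.

\begin{lemma}\label{split}
We can write $M=M^0+M^1$, where $|M^0|\le W$ for a constant $W\lesssim R^{3/5}\log R$ independent of $a,b,\lambda$, and
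\[
\EE\,T_1\int|M^1|^4d\lambda\lessapprox R^{16/5}.
\]
\end{lemma}

Before proving the lemma, we use it to finish the argument.

\medskip
\noindent{\bf 5.1. Proof of Proposition \ref{Phigh}.}
Partition $\RR$ into intervals $J$ of length $1/T_1$, and put $M_J=\inf_JM$. We have $|\widehat\psi(v)|\lesssim(1+|v|)^{-3}$ and $T\ge T_1$. Since $\mu$ is positive, \eqref{phi} gives
\[
\sup_J|H|+T\int_J|H|\,d\lambda\lesssim\int\frac{d\mu(u)}{(1+T_1\operatorname{dist}(u,J))^2}\lesssim M_J .
\]
Consequently
\begin{equation}\label{two}
T\int_J|H|^4d\lambda\lesssim\min\Big(M_J^2\,T\int_J|H|^2d\lambda,\ \ M_J^4\Big).
\end{equation}
If $M_J\le2W$, we use the first bound in \eqref{two}. If $M_J>2W$, then $|M^1|\ge M_J/2$ throughout $J$. So $M_J^4\lesssim T_1\int_J|M^1|^4$, and we use the second bound. Summing over $J$, we get
\[
T\int|H|^4d\lambda\lesssim W^2\,T\int|H|^2d\lambda+T_1\int|M^1|^4d\lambda .
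\]
By \eqref{toH}, \eqref{H2} and Lemma~\ref{split},
\[
\int_\Sigma|\rho(T\bs)|^2d\bs\lessapprox R^{6/5}R^2+R^{16/5}\lesssim R^{16/5}.
\]
This is the required estimate. \hfill$\Box$

\medskip
\noindent{\bf 5.2. Proof of Lemma \ref{split}.}
For dyadic $T'\in[T_0,T_1)$ and $K,K'\in\cD_{T'}$, put
\[
I_{T',K,K'}(\lambda)=\frac1{T'}\int_{T'}^{2T'}\phi(t/T_1)\,\theta_a^K(t)\overline{\theta_b^{K'}(t)}\,e^{-\pi it\lambda}dt .
\]
Define $M^0=M-M^1$, where
\[
M^1=2\Re\sum_{T'}\ \sum_{(K,K')\ne(0,0)}\frac{T'}{T_1}\,I_{T',K,K'} .
\]
Recall that $\phi$ is even and supported in $[-1,1]$, and that $F(-t)=\overline{F(t)}$. By \eqref{verylow} and \eqref{low}, $M^0$ consists of the contribution of $\theta^0_a\overline{\theta^0_b}$ and a negligible error. Hence
\[
|M^0|\lesssim1+\frac1{T_1}\int_{-T_1}^{T_1}\frac{dt}{|z(t)|}\lesssim R^{3/5}\log R .
\]
Conjugating a family conjugates its correlation. So Lemma~\ref{fourth} and Proposition~\ref{Plow} give
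\[
\EE\,T_1\int\Big|\frac{T'}{T_1}I_{T',K,K'}\Big|^4d\lambda
\lesssim\Big(\frac{T'}{T_1}\Big)^3\int_\Sigma|\rho^K(T'\bs)\rho^{K'}(T'\bs)|\,d\bs\lessapprox R^{16/5}.
\]
The sum defining $M^1$ has $O(\log^3R)$ terms, and the lemma follows from the triangle inequality. This completes the proofs of Theorems~A and~B. \hfill$\Box$

\section{Applications}

\noindent{\bf 6.1. Rectangular tori.}
On the torus $\prod_i\RR/\ell_i\ZZ$, the operator $\sum_j(-i\partial_j-2\pi x_j/\ell_j)^2$ has eigenvalues $Q_a(k-x)$, $k\in\ZZ^n$, where $a_j=(2\pi/\ell_j)^2$. The case $x=0$ is the Laplacian. The change of variables $\ell\mapsto a$ preserves null sets, so Theorem~A takes the following form.

\begin{cor}
Fix $x\in\RR^n$. For almost every $\ell$, the number of eigenvalues of this operator that are at most $\lambda^2$ is
\[
(2\pi)^{-n}\omega_n\,\ell_1\cdots\ell_n\,\lambda^n+O\big(\lambda^{\frac n2-\frac15+\eps}\big).
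\]
\end{cor}

\noindent{\bf 6.2. Boxes.}
The Dirichlet eigenvalues of $\prod_i[0,\ell_i]$ are the numbers $Q_a(k)$ with $a_i=(\pi/\ell_i)^2$ and all $k_i\ge1$. The Neumann eigenvalues are those with all $k_i\ge0$.

\begin{proof}[Proof of Theorem C]
For $J\subset\{1,\dots,n\}$, let $N_J(\lambda)$ be the number of $k\in\ZZ^J$ with $\sum_{i\in J}a_ik_i^2\le\lambda^2$, and let $P_J$ be the corresponding remainder. We put $N_\emptyset=1$ and $P_\emptyset=0$. By symmetry in each coordinate,
\[
N_\ell^\pm(\lambda)=2^{-n}\sum_J(\pm1)^{n-\#J}N_J(\lambda)
=\sum_{j=0}^nc_j^\pm(\ell)\lambda^j+2^{-n}\sum_J(\pm1)^{n-\#J}P_J(\lambda).
\]
If $\#J\le1$, then $P_J=O(1)$. If $\#J\ge2$, then Theorem~A and Fubini's theorem give $P_J=O(\lambda^{\#J/2-1/5+\eps})$ for almost every $\ell$. The terms $c_j^\pm\lambda^j$ with $j<n/2$ are $O(\lambda^{(n-1)/2})$, so the first assertion follows.

For every proper subset $J$, the same bounds give $P_J=o(\lambda^{(n-1)/2})$. Therefore
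\[
N_\ell^\pm(\lambda)-\sum_{j=0}^nc_j^\pm(\ell)\lambda^j=2^{-n}P_a(\lambda)+o(\lambda^{(n-1)/2}),
\]
and the second assertion follows from \eqref{omega}.
\end{proof}

\noindent{\bf 6.3. Values of diagonal forms in short intervals.}
Subtracting the estimates of Theorem~A at two nearby radii gives an asymptotic formula that holds in every short interval.

\begin{cor}
Let $n\ge3$ and $9/10-n/4<\kappa<1$. For almost every $a$, as $\lambda\to\infty$,
\[
\#\{k\in\ZZ^n:\ \lambda<Q_a(k)\le\lambda+\lambda^\kappa\}\sim\frac{n\,\omega_n}{2\sqrt{a_1\cdots a_n}}\,\lambda^{\frac n2-1+\kappa}.
\]
\end{cor}

\begin{proof}
The difference of the volume terms is asymptotic to the right-hand side. The two remainders are $O(\lambda^{n/4-1/10+\eps})$, which is of smaller order when $\kappa>9/10-n/4$.
\end{proof}

For $n=4$ this allows intervals of length $\lambda^{-1/10+\eps}$, whereas \eqref{jarnik} requires length $\lambda^{\eps}$.

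\end{document}
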